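# The Ramanujan–Petersson conjecture for Fourier–Jacobi coefficients of degree 3 Siegel cusp forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kohnen's conjecture on the growth of Petersson norms of Fourier–Jacobi coefficients for all Siegel cusp forms of degree 3 and full level. In degree 2 we prove the conjecture in mean square. We assume neither GRH nor a Gan–Gross–Prasad identity.

## 1. Introduction

### 1.1. Main results

Fix $n\ge2$ and $F\in S_k(\mathrm{Sp}_{2n}(\mathbb Z))$, and put $\mathrm e(x)=e^{2\pi ix}$. The coefficients in the expansion
$$F\begin{pmatrix}Z&z\\{}^tz&z'\end{pmatrix}=\sum_{m\ge1}f_m(Z,z)\,\mathrm e(mz')$$
are Jacobi cusp forms of degree $n-1$ and index $m$. We normalize their Petersson norms by
$$b(m)=m^{1-k}\langle f_m,f_m\rangle .$$
If $F\neq0$, the Rankin–Selberg method [KSk, Yz] shows that $b(m)$ has a positive mean value. The following analogue of the Ramanujan–Petersson conjecture is therefore best possible.

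**Conjecture 1** (Kohnen; see [K1, KP]). *We have $b(m)\ll_{F,\epsilon}m^\epsilon$.*

Landau's method gives the exponent $5/9$ in degree 2 [K2] and $7/13$ in degree 3. Wang and Yi [WY] recently obtained $1/3$ in degree 2. The conjecture was proved for Saito–Kurokawa lifts by Kohnen and Sengupta [KSe], and for Ikeda lifts, which have even degree, by Kumar and Paul [KP].

**Theorem 1.1.** *Conjecture 1 holds in degree 3. That is, every $F\in S_k(\mathrm{Sp}_6(\mathbb Z))$ satisfies*
$$\langle f_m,f_m\rangle\ll_{F,\epsilon}m^{k-1+\epsilon}.$$

**Theorem 1.2.** *Every $F\in S_k(\mathrm{Sp}_4(\mathbb Z))$ satisfies*
$$\sum_{m\le N}b(m)^2\ll_{F,\epsilon}N^{1+\epsilon}.$$

**Remark 1.3.** We do not prove the pointwise conjecture in degree 2, where our argument only recovers the exponent $1/3$. Both theorems use the endoscopic classification for symplectic and metaplectic groups, in the form stated in Section 3.1.

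### 1.2. Fourier–Jacobi periods

Xue's refined Gan–Gross–Prasad conjecture [Xu] predicts that $b(m)$ is an average of about $m^{n-1}$ central $L$-values. Paul, Pitale, Saha and Schmidt [PPSS] made this explicit for non-lifts of degree 2 and odd squarefree $m$. Assuming that conjecture and GRH, they obtained the bound of Conjecture 1 for the half-integral weight form attached to $f_m$, and they asked about higher degree. From this point of view, Theorem 1.1 is the period form of the Lindelöf hypothesis on average for a family of $L$-functions of degree 28. We do not use this interpretation.

### 1.3. The method

We express $N^nb(N)$ through an inner product $\langle\Phi,P_N\rangle$ on $\mathrm{SL}_2(\mathbb Z)\backslash(\mathrm{SL}_2(\mathbb R)\times\mathbb R^2/\mathbb Z^2)$. Here $P_N$ is a Poincaré series of norm $\asymp N^{1/2}$. The function $\Phi$ is an additively twisted incomplete Siegel Eisenstein series of degree $2n+1$, integrated against $F\otimes\overline F$.

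The Fourier coefficients of $\Phi$ on a horocycle of height $y$ are matrix coefficients of Hecke operators on $F\overline\theta$, where $\theta$ is a theta function of index about $1/y$. The Ramanujan conjecture on average, for the metaplectic group, bounds the mean square of $\Phi$ there by $N^{n+1}y^{-n}$. By Minkowski's theorem, strips around the horocycles with $y\approx N^{-1/3}$ cover most of the space. This leads to $b(N)\ll N^{1-n/3+\epsilon}$. The remaining points need longer horocycles, but $P_N$ has little mass on them. For $n=3$ these two effects balance exactly.

The link between Fourier–Jacobi coefficients of Eisenstein series and Hecke operators goes back to Murase–Sugano [MS] and Ikeda [Ik]. The untwisted pullback was studied in degree 2 by Böcherer–Heim [BH]. Proposition 3.1 is an instance of the relevance condition of [GGP], proved by the method of residual representations of [GJR, Ya]. A covering by Diophantine approximation, in a different variable, also appears in [WY].

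## 2. Local calculations

### 2.1. Notation

Let $W=\mathbb Q^{2n}$ have symplectic basis $e_1,\dots,e_n,e_1',\dots,e_n'$, spanning the lattice $\Lambda$. Let $U$ be a plane with symplectic basis $e_0,e_0'$, and put $V=W\oplus U$. Groups act on the right. Put $G=\mathrm{Sp}(W)$, $\Gamma=G(\mathbb Z)$ and $\mathrm{SL}_2=\mathrm{Sp}(U)$.

The Heisenberg group $H\subset\mathrm{Sp}(V)$ consists of the maps
$$[v,x]:\quad e_0\mapsto e_0+v+xe_0',\qquad w\mapsto w+\langle w,v\rangle e_0',\qquad e_0'\mapsto e_0'.$$
Put $G^J=G\ltimes H$, $\mathsf n(x)=[0,x]\in\mathrm{SL}_2$ and $\mathsf a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$. Let $J\subset G$ be the stabilizer of $e_n'$, which is the analogue of $G^J$ in degree $n-1$. Let $\mathsf d(r)\in G$ multiply $e_n$ by $r$ and $e_n'$ by $r^{-1}$.

Let $\psi$ be the standard character of $\mathbb Q\backslash\mathbb A$, and $\omega_m$ the Schrödinger–Weil representation with central character $\psi^m(x)=\psi(mx)$. Groups of $\mathbb Z_p$-points have volume 1.

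For a rational matrix $g$, let $\mathrm{den}(g)$ be the least common denominator of its minors. Over a local field, let $\mathrm{ht}(g)$ be the norm of the vector of all minors, including the empty minor 1. We use the maximum norm over $\mathbb Q_p$ and the Euclidean norm over $\mathbb R$. On $G$, this function is submultiplicative and is comparable to the product of the singular values that exceed 1. The standard estimate for the Harish-Chandra function $\Xi$ gives
$$\int_{\mathrm{ht}(g)\le Z}\Xi(g)\,dg\ll Z^{n+\epsilon}\ \text{ over }\mathbb R,\qquad \int_{\mathrm{ht}(g)\le p^j}\Xi(g)\,dg\le(j+1)^Cp^{nj}\ \text{ over }\mathbb Q_p.\tag{2.1}$$

### 2.2. Lagrangian vectors

Let $W^-=\{w^-:w\in W\}$ be a copy of $W$ with the opposite form, and put $\mathbb V=W^-\oplus V$. Let $\mathcal X\subset\bigwedge^{2n+1}\mathbb V$ be the cone of nonzero decomposable vectors that span Lagrangians. The group $G\times G\times\mathrm{SL}_2$ acts on it through $W^-$, $W$ and $U$. Below, $\bigwedge_w$ runs over the basis of $W$.

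The component of $X\in\bigwedge^{2n+1}\mathbb V$ in $\bigwedge^{2n}W^-\otimes V$ has the form $(\bigwedge_ww^-)\wedge z(X)$. Let $u(X)=(t(X),d(X))$ be the coefficients of $e_0,e_0'$ in $z(X)$. The map $u$ is $G\times G$-invariant and $\mathrm{SL}_2$-equivariant.

Put $Y_g=\bigwedge_w(w^-+wg)$, whose coordinates are the minors of $g$, and put $X_0=Y_1\wedge e_0$. If $X\in\mathcal X$ has $t(X)=t\ne0$, its Lagrangian is a graph over $W^-\oplus\langle e_0\rangle$. Hence $X=tX_0\delta$ for a unique $\delta\in G^J$. Directly from the definitions,
$$X_0\delta\cdot(g_1,g_2)=X_0g_1^{-1}\delta g_2,\qquad X_0[v,0]\delta=X_0\delta\,[-v,0]^-,\tag{2.2}$$
where $[\ ,\ ]^-$ denotes the Heisenberg group in $\mathrm{Sp}(W^-\oplus U)$.

For $E\ge1$, let $E_1^2$ be the largest square dividing $E$, and put $H_E=[E_1^{-1}\Lambda,E^{-1}\mathbb Z]$.

**Lemma 2.1.** (i) *Let $\mathbf a_i,\mathbf b_i$ be a symplectic basis of $W^-\oplus W$ with $Y_g=c\,\mathbf a_1\wedge\dots\wedge\mathbf a_{2n}$. Write $v=\sum(\alpha_i\mathbf a_i+\beta_i\mathbf b_i)$ and $x'=x-\sum\alpha_i\beta_i$. Apart from signs and zeros, the coordinates of $X_0g[v,x]\mathsf a(y)$ are*
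$$cy^{1/2},\qquad c\beta_i,\qquad c\beta_i\beta_jy^{-1/2},\qquad cx'y^{-1/2}.$$

(ii) *For $t\geq1$, the set $\Delta_t$ of $\delta\in G^J(\mathbb Q)$ with $tX_0\delta$ integral is*
$$\Delta_t=\{\delta:\mathrm{den}(\delta)\mid t\}=\bigsqcup_{E\mid t}\ \bigsqcup_{\mathrm{den}(g)=t/E}H_EgH_E .$$
*The closure of $g^{-1}H_EgH_E$ in $H(\mathbb A_f)$ has volume $EE_1^{2n}\mathrm{den}(g)\le E^{n+1}\mathrm{den}(g)$.*

*Proof.* Part (i) follows from
$$X_0g[v,x]=c\bigwedge_i(\mathbf a_i+\beta_ie_0')\wedge\Big(e_0+\sum\beta_i\mathbf b_i+x'e_0'\Big).$$

The column of $e_0$ and the row of $e_0'$ in $\delta$ are unit vectors. So a nonzero minor is unchanged, up to sign, if we add or delete both the row and the column of one of these indices. The coordinates of $X_0\delta$ are the minors that use the row of $e_0$ but not that of $e_0'$. This proves the first equality in (ii).

Now take an integral basis in (i), so that $c=\pm1/\mathrm{den}(g)$. Integrality means that $t=E\,\mathrm{den}(g)$ with $E\in\mathbb Z$, $E_1\beta_i\in\mathbb Z$ and $Ex'\in\mathbb Z$. These vectors form the orbit of $tX_0g$ under the group generated by $H_E$ and $H_E^-$. By (2.2), this orbit is $tX_0H_EgH_E$. The volume formula follows from $[\Lambda+\Lambda g:\Lambda]=\mathrm{den}(g)$. ∎

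Let $\mathcal T_t$ denote convolution with the indicator function of the closure of $\Delta_t$ in $G^J(\mathbb A_f)$. It is the product of local operators $\mathcal T_{p^j}$.

### 2.3. Operator norms

Let $\Sigma$ be a unitary representation of $G$, or of its metaplectic cover, over a local field. We say that $\Sigma$ has *exponent* $\le\vartheta$ if a dense set of vectors has matrix coefficients $O(\Xi\,\mathrm{ht}^{\vartheta+\epsilon})$. This holds for a Langlands quotient whose exponents are all at most $\vartheta$ [BW]. The Weil representation has coefficients $O(\mathrm{ht}^{-1/2})$, so tensoring with it lowers $\vartheta$ by $1/2$.

Suppose that $\vartheta\ge0$. Let $A$ be an operator-valued function with $\|A(g)\|\le a(g)$, where $a$ is compactly supported and bi-invariant under the maximal compact subgroup. Then
$$\Big\|\int\Sigma(g)\otimes A(g)\,dg\Big\|\le\int a(g)\,\Xi(g)\,\mathrm{ht}(g)^\vartheta dg.\tag{2.3}$$
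This is the argument of [CHH]. Call the operator $B$. Since $\Xi$ is spherical and ht is submultiplicative, $\langle(B^*B)^r\xi,\xi\rangle\ll_\xi(\int a\,\Xi\,\mathrm{ht}^{\vartheta+\epsilon})^{2r}$ for a dense set of $\xi$. Now let $r\to\infty$.

**Lemma 2.2.** *Over $\mathbb Q_p$, let $\Sigma$ be genuine of exponent $\le\vartheta$, where $\vartheta\ge1/2$. On $\Sigma\otimes\omega_m$ we have, uniformly in $m$,*
$$\|\mathcal T_{p^j}\|\le(j+1)^Cp^{j(n+1/2+\vartheta)}.$$

*Proof.* Put $t=p^j$ and $\Pi=\Sigma\otimes\omega_m$, and let $\mathrm{pr}_E$ be the projection onto $H_E$-fixed vectors. By Lemma 2.1,
$$\mathcal T_t=\sum_{E\mid t}tE_1^{2n}\ \mathrm{pr}_E\Big(\int_{\mathrm{ht}(g)=t/E}\Pi(g)\,dg\Big)\mathrm{pr}_E .$$
The restriction of $\Pi$ to $G$ has exponent $\le\vartheta-1/2$. Apply (2.3) and (2.1). ∎

**Lemma 2.3.** *Over $\mathbb R$, let $\mathsf k$ be a function on $G^J$ with $|\mathsf k|\le1$, supported where $\|X_0\delta\,\mathsf a(y)\|\le Zy^{1/2}$. Then $\mathsf k(g[v,x])=0$ unless $\mathrm{ht}(g)\le Z$, and*
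$$\iint|\mathsf k(g[v,x])|\,dv\,dx\ll(yZ)^{n+1}\mathrm{ht}(g)^{-n}.\tag{2.4}$$
*If $\Sigma$ has exponent $\le\vartheta$, where $\vartheta\geq1/2$, then $\mathsf k$ acts on $\Sigma\otimes\omega_m$ with norm*
$$\ll m^{-n/2}y^{n/2+1}Z^{n+1/2+\vartheta+\epsilon}.\tag{2.5}$$

*Proof.* Take an orthonormal basis in Lemma 2.1(i), so that $|c|=\mathrm{ht}(g)$. On the support we have $\mathrm{ht}(g)\le Z$, and $|\beta|^2$ and $|x'|$ are $O(yZ/\mathrm{ht}(g))$. Since $Y_g\wedge\bigwedge_ww$ has norm 1, we have $dv=\mathrm{ht}(g)\,d\beta$. This proves (2.4).

The operator in question is $\int\Sigma(g)\otimes A(g)\,dg$, where $A(g)=\iint\mathsf k(g[v,x])\,\omega_m(g[v,x])\,dv\,dx$. Plancherel's formula for $H$ gives
$$\|A(g)\|_{\rm HS}^2\ll m^{-n}\int\Big(\int|\mathsf k(g[v,x])|\,dx\Big)^2dv\ll m^{-n}\,\mathrm{ht}(g)\Big(\frac{yZ}{\mathrm{ht}(g)}\Big)^{n+2}.$$
Now (2.3) and (2.1) give (2.5). ∎

### 2.4. A constraint on Fourier–Jacobi models

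Write $\mathsf P_i$ for the standard maximal parabolic subgroup with Levi factor containing $\mathrm{GL}_i$, and $\mathsf N_i$ for its unipotent radical.

**Lemma 2.4.** *Let $\pi_1,\pi_2$ be representations of $\mathrm{Mp}_{2r}(\mathbb Q_p)$ of finite length, exactly one of them genuine, and let $\omega$ be a Weil representation. Suppose that $\pi_2$ embeds in $\mathrm{Ind}_{\mathsf P_2}(\mu\circ\det\otimes\,\pi_0)$ and that $\mathrm{Hom}(\pi_1\otimes\omega,\pi_2)\ne0$. Then the cuspidal support of $\pi_1$ contains a character of absolute value $|\mu|$.*

*Proof.* We ignore unitary twists. By Frobenius reciprocity, $\mathrm{GL}_2$ acts on a quotient of $(\pi_1\otimes\omega)_{\mathsf N_2}$ through $(\mu|\cdot|^{r-1/2})\circ\det$. Realize $\omega$ on vector-valued Schwartz functions on $\mathbb Q_p^2$, and filter it by the two orbits of $\mathrm{GL}_2$.

If the origin contributes, the normalized Jacquet module of $\pi_1$ contains $(\mu|\cdot|^{-1/2})\circ\det$. The cuspidal support of this character contains $\mu$.

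The open orbit gives a representation compactly induced from the mirabolic subgroup, and $\mathsf N_1$ acts trivially on the inducing space. If it contributes, $\mathrm{GL}_1$ acts on a quotient of $(\pi_1)_{\mathsf N_1}$ by
$$\mu|\cdot|^{r-1/2}\cdot|\cdot|\cdot|\cdot|^{-1/2}=\mu|\cdot|^r .$$
The last two factors on the left come from the modulus of the mirabolic subgroup and from $\omega$. After normalization this character is $\mu$. ∎

### 2.5. The local period for Miyawaki lifts

In this subsection $n=3$, and we work over $\mathbb Q_p$. Let $\mu$ be a unitary unramified character. Let $\tau$ be a tempered unramified representation of $\mathrm{PGL}_2$, with Hecke eigenvalues $\lambda(p^j)$, and put $\lambda(p^j)=0$ for $j<0$. Let $\tilde\pi$ be an unramified unitary representation of $\mathrm{PGSp}_6$ whose restriction to $G$ is $\mathrm{Ind}_{\mathsf P_2}(\mu\circ\det\otimes\,\tau|_{\mathrm{SL}_2})$. Let $v_0$ be its spherical vector.

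Let $\Pi_m$ be the representation of $G^J$ unitarily induced from the character $\mu\circ\det\otimes\,\psi^m$ of $\mathsf P_3\ltimes[\langle e_1',e_2',e_3'\rangle,\mathbb Q_p]$. Let $g_m$ be the similitude that multiplies $e_0,\dots,e_3$ by $m$ and fixes the $e_i'$. Then
$$(\iota_m\xi)(\delta)=|m|^3\xi(g_m^{-1}\delta g_m)$$
defines an isometry $\Pi_m\to\Pi_1$.

**Lemma 2.5.** *Up to a scalar there is a unique $G$-invariant sesquilinear form $\ell$ on $\Pi_1\times\tilde\pi$. It can be normalized to equal 1 on the spherical unit vectors. Then, for $m\in\mathbb Z_p\setminus0$ and all $G^J(\mathbb Z_p)$-fixed $\xi\in\Pi_m$,*
$$|\ell(\iota_m\xi,g_mv_0)|\ll(1+v_p(m))^2\|\xi\|.$$

*Proof.* Each constituent of $\tau|_{\mathrm{SL}_2}$ induces irreducibly to $G$ [Mo], and each such summand carries at most one form [Su]. The group $G$ has two orbits on the homogeneous space defining $\Pi_1$. A contribution from the closed orbit would require an exponent $\pm3/2$ in $\tilde\pi$, so there is none.

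The open orbit is represented by $[e_3,0]$. Its stabilizer $Q$ is the mirabolic subgroup of $\mathrm{GL}_3$ times $\mathsf N_3$. A form on this orbit comes from a $\psi$-Whittaker functional for $\mathrm{SL}_2$ on the $\mu\circ\det$-part of $\tilde\pi_{\mathsf N_2}$. Only one summand has such a functional, which proves uniqueness.

Let $\mathcal W_v$ be the corresponding degenerate Whittaker function. We can take
$$\ell(\xi,v)=\int_{Q\backslash G}\xi([e_3,0]g)\overline{\mathcal W_v(g)}\,dg,$$
which converges because $\tau$ is tempered.

A spherical $\xi\in\Pi_m$ is determined by the numbers $c_j=\xi([p^je_3,0])$. They are constant for $j\ge0$ and vanish for $2j<-v_p(m)$. Moreover $\|\xi\|^2\asymp\sum|c_j|^2p^{-3j}$. Conjugating the variable of integration by $g_m$ contributes $|m|^{-6}$, and $\mathcal W_{v_0}(g_m\,\cdot)$ contributes $|m|^3$. The Iwasawa decomposition therefore gives, up to a factor of size $\asymp1$,
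$$\ell(\iota_m\xi,g_mv_0)=\sum_jc_j\,\mu(p)^jp^{-3j/2}\lambda(p^{2j+v_p(m)}).$$
For $m=1$ this equals $c_0(1+x)/((1-\alpha^2x)(1-\alpha^{-2}x))$, with $|\alpha|=1$ and $|x|=p^{-3/2}$. So it has size $\asymp|c_0|$. The bound follows from $|\lambda(p^j)|\le j+1$. ∎

## 3. The products $F\overline\theta$

### 3.1. Automorphic representations

By the triangle inequality and [KSe], we may assume that $F$ is a Hecke eigenform of degree $n\in\{2,3\}$ and is not a Saito–Kurokawa lift. Let $\Psi$ be its adelization and $\pi$ the representation of $G(\mathbb A)$ that it generates. Since $k\ge10$, the component $\pi_\infty$ is a discrete series representation.

We take the parameters of genuine representations with respect to $\psi^{-m}$. We use the following facts.

**(a)** Every discrete automorphic representation of $\mathrm{Sp}_{2r}$ or $\mathrm{Mp}_{2r}$ has an elliptic parameter $\boxplus\tau_i[d_i]$, which gives almost all of its Satake parameters [Ar, GI]. The $\tau_i$ are self-dual unitary cuspidal representations of general linear groups. The parameter is called *generic* if all $d_i=1$. In that case each local component lies in the $L$-packet of the local parameter [GI, Is]. It then has exponent $\le1/2$, by the Jacquet–Shalika bound.

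**(b)** The parameter of $\pi$ is cuspidal on $\mathrm{GL}_{2n+1}$, unless $n=3$ and $F$ is a *Miyawaki lift* (see [CR]). In the latter case it is $\mathrm{Ad}(\tau_1)\boxplus\tau_2[2]$, where $\tau_1,\tau_2$ come from elliptic eigenforms of level one. In both cases every $\pi_p$ has exponent $\le1/2$.

**(c)** Suppose that $\Sigma$ has parameter $\tau_2[3]$. Then each $\Sigma_p$ is induced from $\mu_p\circ\det$ on $\mathsf P_3$, where $\mu_p$ is a Satake character of $\tau_{2,p}$. Also $\Sigma_\infty$ has the infinitesimal character of the parameter [LW]. This is $(a+1,a,a-1)$ with $a>9$, so unitarity forces $\Sigma_\infty$ to have exponent $\le1$. The same exponent bound holds for each $\Sigma_p$.

### 3.2. The spectral decomposition

Let $m\in\mathbb Q_{>0}$, and let $\theta_\phi$ be the theta function attached to $\phi\in\omega_m$.

**Proposition 3.1.** *Let $\Psi'\in\pi$. Only the following representations of $\mathrm{Mp}_{2n}(\mathbb A)$ occur in the spectral decomposition of $\Psi'\overline{\theta_\phi}$:*

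1. *cuspidal representations with generic parameter;*
2. *representations unitarily induced from $\chi\otimes\sigma$, where $\chi$ is a character and $\sigma$ is cuspidal on $\mathrm{Mp}_{2n-2}$ with generic parameter;*
3. *if $F$ is a Miyawaki lift, representations with parameter $\tau_2[3]$.*

*Moreover, $\Psi'|_{J(\mathbb A)}$ lies in a sum of representations $\sigma\otimes\omega_{m'}$, with $m'>0$ and $\sigma$ as in 2.*

*Proof.* The Fourier coefficients of $\Psi'$ are supported on positive definite matrices. Those of $\theta_\phi$ are supported on matrices of rank at most one. So the constant terms of $\Psi'\overline{\theta_\phi}$ along $\mathsf P_i$ vanish for $i\ge2$.

The constant term along $\mathsf P_1$ is a sum of Fourier–Jacobi coefficients of $\Psi'$, and any one of them can be isolated by the choice of $m$ and $\phi$. Hence the last assertion follows from the first.

It remains to consider a space $\Sigma$, not orthogonal to all the $\Psi'\overline{\theta_\phi}$, of one of the following kinds.

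- (A) $\Sigma$ is cuspidal with non-generic parameter.
- (B) $\Sigma$ consists of the Eisenstein series induced from $\chi|\cdot|^s\otimes\sigma$, where $\sigma$ is cuspidal with non-generic parameter. By meromorphic continuation we may take $s$ in general position, with large real part.
- (C) $\Sigma$ is a residue of such a series, where now $\sigma$ has generic parameter. By (a), the pole must be at $s=1/2$, and $\Sigma$ has parameter $\chi[2]\boxplus\sigma$.

Choose a summand $\tau[d]$ of the non-generic parameter with $d\ge2$ maximal, and let $\tau$ be on $\mathrm{GL}_a$.

*Step 1: an auxiliary representation.* We construct an irreducible automorphic representation $\mathcal E$ of $\mathrm{Mp}_{2n+2a}(\mathbb A)$ whose constant term along $\mathsf P_a$ contains $\tau|\det|^{-(d+1)/2}\otimes\Sigma$. Its other exponents, if any, will depend on $s$.

In case (A), consider the Eisenstein series induced from $\tau|\det|^z\otimes\Sigma$. Its intertwining operator is the product of finitely many local operators, which vanish at no $z$, and of
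$$\frac{L^S(z,\tau\times\Sigma)\,L^S(2z,\tau,\mathrm{Sym}^2)}{L^S(z+1,\tau\times\Sigma)\,L^S(2z+1,\tau,\mathrm{Sym}^2)}.$$
Since $d$ is maximal, this has a pole at $z=(d+1)/2$. The leading Laurent coefficients are square-integrable, and we let $\mathcal E$ be an irreducible summand of their span.

Case (C) is the same. The one additional term in the constant term involves the series induced from $\chi|\cdot|^z\otimes\sigma$, and it is regular at $z=3/2$. In case (B), apply the construction to $\sigma$, obtaining $\mathcal E_0$, and take the Eisenstein series induced from $\chi|\cdot|^s\otimes\mathcal E_0$.

Let $p$ be a prime where everything is unramified, and let $\alpha$ be a Satake character of $\tau_p$. The spherical representation $\mathcal E_p^\vee$ embeds in the representation induced from a spherical representation of the Siegel Levi with non-positive exponents. The latter is a product of characters attached to unlinked segments. Up to a quadratic twist, one of these segments begins with $\alpha|\cdot|^{-(d+1)/2},\alpha|\cdot|^{-(d-1)/2}$. Hence
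$$\mathcal E_p^\vee\hookrightarrow\mathrm{Ind}_{\mathsf P_2}(\mu\circ\det\otimes\,\pi_0),\qquad|\mu|=|\cdot|^{-c},\quad\tfrac12<c<\tfrac{d+1}2.\tag{3.1}$$

*Step 2: multiplication by a theta function.* Let $\mathsf E\in\mathcal E$. Let $\theta=\sum_{x\in\mathbb Q^a}\theta^x$ be a theta function on $\mathrm{Mp}_{2n+2a}$, written in the mixed model. The constant term of $\mathsf E\theta$ along $\mathsf P_a$ is
$$\mathsf E_{\mathsf N_a}\theta^0+\big(\mathsf E\,(\theta-\theta^0)\big)_{\mathsf N_a}.$$
Project both terms onto the $\tau\otimes\pi$-isotypic cusp forms on the Levi subgroup.

The second projection decays rapidly as $|\det|\to\infty$ and has moderate growth as $|\det|\to0$. If it were nonzero, its Mellin transform would give a nonzero map
$$\mathcal E_p\otimes\omega\to\mathrm{Ind}(\tau_p|\det|^{-z}\otimes\pi_p)$$
with $\mathrm{Re}\,z$ arbitrarily large. The exponents of the target are either large or at most $1/2$ in absolute value. This contradicts (3.1) and Lemma 2.4. So the second projection vanishes. By our assumption on $\Sigma$, the first is nonzero for suitable data, and it has the exponent $-d/2$.

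*Step 3: conclusion.* Take the component of $\mathsf E\theta$ attached to the cuspidal datum $\tau\otimes\pi$. Such components exist for all functions of uniform moderate growth [BPCZ, §2.9]. By Step 2 it has finitely many exponents, so it is an automorphic form on $\mathrm{Sp}_{2n+2a}$. We remove the exponents that depend on $s$ by projecting onto an infinitesimal character. What remains is nonzero and has the single exponent $-d/2$, so it is square-integrable.

By (a), this form has an elliptic parameter. The associated isobaric representation is that of $\pi$ together with $\tau|\det|^{\pm d/2}$. Hence $\tau|\det|^{d/2-1}$ occurs in the isobaric representation of $\pi$. Since $a\le n$, it follows from (b) that $F$ is a Miyawaki lift and that $\tau[d]$ is $\tau_2[3]$ or $\mathrm{Ad}(\tau_1)[2]$. Both have dimension 6, so we are in case (A).

Finally, apply Lemma 2.4 with $\pi_2=\pi_p$. It shows that $\Sigma_p$ has a unitary Satake parameter. By Deligne's theorem, this excludes $\mathrm{Ad}(\tau_1)[2]$. ∎

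### 3.3. Hecke operators in mean square

Let $m\geq1$ be an integer. The theta decomposition identifies $\mathcal L_m=L^2(G^J(\mathbb Q)\backslash G^J(\mathbb A),\psi^m)$ with the tensor product of $\omega_m$ and the genuine $L^2$-space of $\mathrm{Mp}_{2n}$.

Let $Z_w\in\mathrm{Lie}\,H(\mathbb R)$ correspond to $w\in W$. The operator $\mathcal H=-m^{-1}\sum_wZ_w^2$ acts on $\omega_m$ as a harmonic oscillator, with spectrum independent of $m$. Put $A=n+3$ and
$$D_m=\sum_\phi\Psi\overline{\theta_\phi}\otimes\mathcal H^{-A}\phi .$$
Here $\phi$ runs over an orthonormal $\mathcal H$-eigenbasis of the $H(\widehat{\mathbb Z})$-fixed vectors of $\omega_m$. Every smooth $H(\widehat{\mathbb Z})$-invariant $\Upsilon\in\mathcal L_m$ then satisfies
$$\int_{G(\mathbb Q)\backslash G(\mathbb A)}\Upsilon\,\overline\Psi=\langle\mathcal H^A\Upsilon,D_m\rangle.\tag{3.2}$$
Write $D_m=D_m^{\rm gen}+D_m^{\rm ex}$, where $D_m^{\rm ex}$ is the contribution of case 3 of Proposition 3.1.

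**Proposition 3.2.** *We have $\|D_m\|^2\ll m^n$, $\|D_m^{\rm ex}\|\ll m^\epsilon$, and*
$$\sum_{t\le Z}t^{-2n-2}\|\mathcal T_tD_m^{\rm gen}\|^2\ll m^n(mZ)^\epsilon .$$

*Proof.* By Poisson summation, $|\theta_\phi(g)|^2=\sum_{v\in W}\langle\omega_m([vg,0])\phi,\phi\rangle$. Siegel's mean value theorem then gives $\|\theta_\phi\|^2\le2\|\phi\|^2$. The $H(\widehat{\mathbb Z})$-fixed vectors in the finite part of $\omega_m$ form a space of dimension $(2m)^n$. Since $\Psi$ and its derivatives are bounded,
$$\|(1+\Delta)D_m\|^2\ll m^n,\tag{3.3}$$
where $\Delta\geq0$ is the Laplacian of $\mathrm{Mp}_{2n}(\mathbb R)$ acting on the first factor. This proves the first bound.

For the second bound, extend $\Psi$ to $\mathrm{PGSp}_6(\mathbb A)$. Conjugate by the rational similitude $g_m$, and translate by the element of $G(\mathbb R)$ proportional to $g_m^{-1}|_W$. This identifies $\mathcal L_m$ with $\mathcal L_1$ and preserves $\mathcal H$. In (3.2), it replaces $\Psi$ by its translate under the finite part of $g_m$. By (c), the exceptional part of $\mathcal L_m$ has the local components $\Pi_m$ of Section 2.5. By Lemma 2.5 the period factors, and
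$$\|D_m^{\rm ex}\|\le\|D_1^{\rm ex}\|\prod_{p\mid m}C(1+v_p(m))^2\ll m^\epsilon .$$

For the third bound, let $\Sigma$ occur in $D_m^{\rm gen}$. Write $t=t't''$ with $t'\mid(2m)^\infty$ and $(t'',2m)=1$. There are $O((mZ)^\epsilon)$ values of $t'$, and Lemma 2.2 gives $\|\mathcal T_{t'}\|\ll t'^{\,n+1+\epsilon}$.

At a prime $p\nmid2m$, let $\phi_0\in\omega_m$ be the spherical unit vector. Then $\mathcal T_{p^j}$ acts on the spherical vector of $\Sigma_p$ by
$$p^j\int_{\mathrm{ht}(g)=p^j}\langle\omega_m(g)\phi_0,\phi_0\rangle\,\Sigma_p(g)\,dg .$$
These are the coefficients of the unramified doubling integral. By its evaluation [Ga], the eigenvalue of $t''^{\,-n-1/2}\mathcal T_{t''}$ is, up to a quadratic character, the Dirichlet coefficient $\lambda(t'')$ of
$$L(s,\Sigma)\prod_{i=1}^n\zeta(2s+2i-1)^{-1}.$$

Here $L(s,\Sigma)$ is a product of $L$-functions of unitary cuspidal representations $\tau$. Their unramified coefficients satisfy $|\lambda_\tau|^2\le\lambda_{\tau\times\tilde\tau}$. X. Li [LX] proved that $L(1+\epsilon,\tau\times\tilde\tau)\ll C(\tau)^\epsilon$, where $C$ is the analytic conductor. Therefore
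$$\sum_{t''\le Z}\frac{|\lambda(t'')|^2}{t''}\ll(Z\,C(\Sigma))^\epsilon .$$
The archimedean part of $C(\Sigma)$ is bounded by a fixed power of the least eigenvalue of $1+\Delta$ on $\Sigma_\infty$. In view of (3.3), it remains to show that the finite part is $\ll m^{O(1)}$.

For $p\mid2m$, the representation $\Sigma_p$ has a vector fixed by a principal congruence subgroup of level $p^r$, with $r\ll v_p(2m)$. Choose a flat doubling section supported on the image of this subgroup, so that its zeta integral is 1. The doubling factor $\gamma(s+\frac12,\Sigma_p)$ is then the zeta integral at $-s$ of the intertwined section.

The section has level $p^{O(r)}$. By reduction to rank one, the intertwined section is $O(p^{O(r|s|)})$ on the maximal compact subgroup as $s\to-\infty$. Its zeta integral converges absolutely there and obeys the same bound. The doubling $\gamma$-factor is that of the parameter [GS], so it has size $p^{(c+O(1))|s|}$, where $c$ is the conductor exponent. Hence $c\ll r$. ∎

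### 3.4. Periods over the Jacobi subgroup

**Lemma 3.3.** *For integers $d\ge1$, uniformly in $g',g''\in G(\mathbb R)$,*
$$\int_{J(\mathbb Z)\backslash J(\mathbb R)}\Psi(\mathsf d(d)jg')\overline{\Psi(jg'')}\,dj\ll d^{-n+1/2+\epsilon}.$$

*Proof.* For $\xi\in\pi$, let $\|\xi\|_*$ be the supremum of the $L^2(J(\mathbb Q)\backslash J(\mathbb A))$-norms of $j\mapsto\xi(j\,\mathsf d(r)g)$, over $r\in\mathbb A_f^\times$ and $g\in G(\mathbb R)$. Let $\mathcal U_p$ be $\pi_p(\mathsf d(p))$ followed by averaging over the $\mathbb Z_p$-points of the unipotent radical of $J$.

Write the integral adelically and conjugate $j$ by the rational element $\mathsf d(d)$. This bounds it by $O(\|\prod_p\mathcal U_p^{v_p(d)}\Psi\|_*)$. So it suffices to prove, for $\xi$ spherical at $p$, that
$$\|\mathcal U_p^j\xi\|_*\le(j+1)^Cp^{-(n-1/2)j}\|\xi\|_*.\tag{3.4}$$

On the Klingen-parahoric fixed vectors of $\pi_p$, the operator $\mathcal U_p$ satisfies a polynomial of degree $2n$. Its roots are $p^{-n}$ times the Satake parameters and their inverses. By (b), this reduces (3.4) to the case $j<2n$.

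The remark on minors in Lemma 2.1 shows that, for $\delta\in J$ and $i\ge0$,
$$\mathrm{ht}(\delta\,\mathsf d(p^i))=\mathrm{ht}(\mathsf d(p^{-i})\delta)=p^i\,\mathrm{ht}(\delta).$$
Let $\mathcal T^J$ be the analogue of $\mathcal T$ for $J$. Apply the Iwasawa decomposition to the Hecke operator of the set $\{\mathrm{ht}(g)\le p^j\}$. This gives
$$\lambda_j\xi=\sum_{i=0}^jp^{2ni}\,\mathcal T^J_{p^{j-i}}\mathcal U_p^i\xi+\sum_{i=1}^j\pi_p(\mathsf d(p^{-i}))\,\mathcal T^J_{p^{j-i}}\xi,\qquad\lambda_j\ll p^{(n+1/2)j}.$$
By Proposition 3.1 and Lemma 2.2 in degree $n-1$, the operator $\mathcal T^J_{p^i}$ has norm $O(p^{ni})$ for $\|\cdot\|_*$. The term $i=j$ of the first sum is $p^{2nj}\mathcal U_p^j\xi$. So (3.4) follows by induction on $j$. ∎

## 4. Global results

### 4.1. The basic inner product

Fix a small $\epsilon>0$, and an even integer $\kappa$ that is large in terms of $\epsilon$. Let $N$ be a large integer, and put
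$$T=N^{1/2},\qquad L=N^\epsilon,\qquad q=q(y)=T/\sqrt y .$$
We write $A\preccurlyeq B$ if $A\ll_{F,\epsilon}L^CB$ for an absolute constant $C$. A quantity is *negligible* if it is $O(N^{-100})$.

Let $\mathcal Z$ be the quotient of $\mathrm{SL}_2(\mathbb R)\times\mathbb R^2/\mathbb Z^2$ by the action $(h,\xi)\mapsto(\gamma h,\gamma\xi)$ of $\mathrm{SL}_2(\mathbb Z)$, where $\xi$ is a column vector. For $\Omega\in C_c^\infty(\bigwedge^{2n+1}\mathbb V_{\mathbb R})$, define a function on $\mathcal Z$ by
$$\Phi_\Omega(h,\xi)=\iint_{(\Gamma\backslash G(\mathbb R))^2}\sum_{X\in\mathcal X(\mathbb Z)}\mathrm e(u(X)\xi)\,\Omega\big(T^{-1}X\cdot(g_1,g_2,h)\big)\Psi(g_1)\overline{\Psi(g_2)}\,dg_1dg_2 .$$
Counting lattice points gives $\Phi_\Omega\ll_\Omega(N\|h\|)^{O(1)}$.

Let $\mathcal W$ be the function of weight $\kappa$ on $\mathrm{SL}_2(\mathbb R)$ with $\mathcal W(\mathsf n(x)\mathsf a(y))=y^{\kappa/2}\mathrm e(x+iy)$. Define
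$$P_M(h,\xi)=\sum_{\gamma\in\mathsf n(\mathbb Z)\backslash\mathrm{SL}_2(\mathbb Z)}\mathrm e\big((0,1)\gamma\xi\big)\,\mathcal W(\mathsf a(M)\gamma h).$$
By unfolding, the $P_M$ are mutually orthogonal and $\|P_M\|^2\asymp M$. Counting primitive vectors gives $\int|P_M(h,\xi)|^2d\xi\ll M$ for every $h$.

**Lemma 4.1.** *There are a function $\Omega_0$ supported in $\{u\ne0\}$ and a constant $c_0>0$, both independent of $N$, such that*
$$|\langle\Phi_{\Omega_0},P_M\rangle|\gg N^nb(M)\qquad\text{for }N\le M\le(1+c_0)N .$$

*Proof.* The elements of $\mathcal X$ with $u=(0,1)$ are
$$X(g,v)=\bigwedge_w\big(w^-+wg-\langle wg,v\rangle e_0\big)\wedge(e_0'+v),\qquad g\in G,\ v\in W.$$
Such an element is integral exactly when $g\in\Gamma$ and $v\in\Lambda$. Let $\mathsf t_v(x)$ be the transvection $w\mapsto w+x\langle w,v\rangle v$. Then
$$X(g,v)\cdot(g_1,g_2)=X(g_1^{-1}gg_2,vg_2),$$
$$X(g,v)\mathsf n(x)=X(g\mathsf t_v(x),v),\qquad X(g,v)\mathsf a(y)=y^{-1/2}X(g,y^{1/2}v).$$
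So the part of $\Phi_\Omega(\mathsf n(x)h,0)$ with $u=(0,1)$ is
$$\int_{\Gamma\backslash G(\mathbb R)}\sum_{v\in\Lambda}\int_{G(\mathbb R)}\Omega\big(T^{-1}X(g,vg_2)h\big)\Psi\big(\mathsf t_v(x)g_2g^{-1}\big)\overline{\Psi(g_2)}\,dg\,dg_2.\tag{4.1}$$
Unfolding $P_M$ picks out the $M$-th Fourier coefficient of (4.1) in $x$. The vector $v=0$ does not contribute. The $\Gamma$-orbit of $se_n'$, for $s\geq1$, contributes only if $M=s^2l$. It then involves the term $\Psi_l$ of index $l$ in the Fourier–Jacobi expansion of $\Psi$.

The form $f_l$ is a lowest weight vector for $J(\mathbb R)$, so its normalized matrix coefficient depends only on $k$ and $l$. Conjugation by $\mathsf d(\sqrt l)$ changes the index to 1. Hence
$$\int_{J(\mathbb Z)\backslash J(\mathbb R)}\Psi_l(jg')\overline{\Psi_l(jg'')}\,dj=\frac{b(l)}l\,\mathcal B\big(\mathsf d(\sqrt l)g',\mathsf d(\sqrt l)g''\big).$$
Here $\mathcal B$ is continuous, depends only on $k$, and satisfies $\mathcal B(1,1)>0$.

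Replace $g_2$ by $\mathsf d(\sqrt l)^{-1}g_2$ and $h$ by $\mathsf a(M)^{-1}h$. The Jacobians are $l^n$ and $M$, and we obtain
$$\langle\Phi_\Omega,P_M\rangle=c_\Omega(\sqrt M/T)\cdot M\sum_{s^2l=M}l^{n-1}b(l),$$
where
$$c_\Omega(r)=\iiint\Omega\big(rX(g,e_n'g_2)h\big)\,\mathcal B(g_2g^{-1},g_2)\,\overline{\mathcal W(h)}\,dg\,dg_2\,dh .$$
The variables run over $g\in G(\mathbb R)$, $g_2\in J(\mathbb R)\backslash G(\mathbb R)$ and $h\in\mathsf a(\mathbb R_{>0})\mathrm{SO}(2)$. They are coordinates on an open subset of $\mathcal X(\mathbb R)$. If $\Omega_0\ge0$ is a small bump at $X(1,e_n')$, then $c_{\Omega_0}(r)\neq0$ for $r$ near 1. Since all $b(l)\ge0$, the lemma follows. ∎

Let $\beta$ be the reproducing kernel for holomorphic functions of weight $\kappa$ on $\mathrm{SL}_2(\mathbb R)$. It satisfies $\beta(s)\ll\|s\|^{-\kappa}$. Put
$$\Phi^{\rm hol}(h,\xi)=\int\Phi_{\Omega_0}(hs,\xi)\beta(s)\,ds,\qquad\Omega(X)=\int_{\|s\|\le L}\Omega_0(Xs)\beta(s)\,ds,\qquad\Phi=\Phi_\Omega .$$
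Then $\Phi$ has weight $\kappa$, and $\Phi-\Phi^{\rm hol}$ is negligible for $\|h\|\le N^2$. Since $P_M$ is holomorphic of weight $\kappa$,
$$N^nb(M)\ll|\langle\Phi,P_M\rangle|+1\qquad(N\le M\le(1+c_0)N).\tag{4.2}$$

The function $\Omega$ is supported where $\|X\|\ll L$ and $|u(X)|\gg L^{-1}$. Its partial derivatives of order $r$ are $O_r(L^r)$. We write
$$\Phi(\mathsf n(x)\mathsf a(y),\xi)=\sum_t\mathrm e(t\xi_1)\,\Phi_t(x,y,\xi_2),$$
where $\Phi_t$ collects the $X$ with $t(X)=t$. It vanishes unless $|t|\ll Lq$. Negative $t$ are always treated in the same way as positive $t$.

A small additive twist can be absorbed into $\Omega$. Indeed, for $h=\mathsf n(x)\mathsf a(y)$,
$$\mathrm e(\eta\,d(X))=\mathrm e(-tx\eta)\ \mathrm e\big(\eta T\sqrt y\cdot d(T^{-1}Xh)\big).\tag{4.3}$$

### 4.2. The mean square on long horocycles

**Proposition 4.2.** *If $N^{-1}\le y\le T^{-2/3}$ and $|\xi_2|\le L^{-3}/(T\sqrt y)$, then*
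$$\int_0^1\!\!\int_0^1|\Phi(\mathsf n(x)\mathsf a(y),\xi)|^2\,d\xi_1\,dx\preccurlyeq N^{n+1}y^{-n}.$$

*Proof.* The function is a Fourier series in $\mathrm e(t\xi_1+\mu x)$, where $\mu=m-t\xi_2$ and $t,m\in\mathbb Z$. Call its coefficients $Q(t,m)$.

*The range of $m$.* The corresponding coefficient of $\Phi^{\rm hol}$ is a multiple of $y^{\kappa/2}e^{-2\pi\mu y}$. By the polynomial bound for $\Phi^{\rm hol}$, it vanishes if $\mu\le0$. Comparing with the heights $Ly$ and $y/2$, we see that the terms with $\mu y<L^{-1}$ or $\mu y>L$ are negligible. Also $|t\xi_2|\ll L^{-2}/y$. So we may assume that
$$(2Ly)^{-1}\le m\le2L/y .$$

*The terms $t\ne0$.* By (4.3) we may set $\xi_2=0$, after replacing $\Omega$ by a function with the same support and derivative bounds. Put $\mathsf k(\delta)=\Omega(T^{-1}tX_0\delta\,\mathsf a(y))$. By (2.2),
$$\overline{Q(t,m)}=\iint\overline{\Psi(g_1)}\Psi(g_2)\int_0^1\sum_{\delta\in\Delta_t}\overline{\mathsf k}\big(g_1^{-1}\delta g_2\mathsf n(x)\big)\mathrm e(mx)\,dx\,dg_1\,dg_2 .$$
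The inner integral is the kernel of $\mathcal T_tR(\overline{\mathsf k})$ on $\mathcal L_m$, where $R$ is the right regular representation. Applying (3.2) in both variables gives
$$\overline{Q(t,m)}=\langle R(\mathsf k')\,\mathcal T_tD_m,D_m\rangle,\qquad\mathsf k'=\mathcal H^A*\overline{\mathsf k}*\mathcal H^A .$$

We have $\mathsf a(y)^{-1}[v,0]\mathsf a(y)=[y^{-1/2}v,0]$. Together with (2.2), this shows that a left or right $Z_w$-derivative of $\mathsf k$ is $y^{-1/2}$ times the function attached to a Lie derivative of $\Omega$. Since $my\gg L^{-1}$, we get $\mathsf k'\preccurlyeq1$. So Lemma 2.3 applies with $Z\ll Lq/t$.

On the generic spectrum we take $\vartheta=1/2$ and obtain $\|R(\mathsf k')\|\preccurlyeq(yq/t)^{n+1}$. By Proposition 3.2, the contribution of $D^{\rm gen}_m$ to $\sum_{t\neq0}|Q(t,m)|^2$ is
$$\preccurlyeq(yq)^{2n+2}m^{2n}\preccurlyeq y^2q^{2n+2}.$$

On the exceptional spectrum we have $n=3$ and $\vartheta=1$. By Lemmas 2.2 and 2.3 and Proposition 3.2, its contribution to $Q(t,m)$ is $\preccurlyeq y^4q^{9/2}$. The sum of the squares over $t$ is $\preccurlyeq y^8q^{10}\le y^2q^8$, because $y^2q\le1$.

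Summing over $m$, the terms $t\ne0$ contribute $\preccurlyeq yq^{2n+2}=N^{n+1}y^{-n}$.

*The term $t=0$.* Here $u(X)=(0,d)$, where $|d|$ lies within a factor $O(L)$ of $T\sqrt y$. Take $d>0$. Then $X=dX(\gamma,v/d)$ with $v\in\Lambda$ and $\gamma\in G(\mathbb Q)$. Let $\lambda_r\ll r^{n+1/2+\epsilon}$ be the eigenvalue on $\Psi$ of the Hecke operator of $\{\mathrm{den}(\gamma)\mid r\}$. The vector $v=0$ contributes $\preccurlyeq|\lambda_d|$.

If $v\neq0$, we use $\Gamma$ to arrange that $v=rse_n'$ and $d=rd_0$ with $(s,d_0)=1$. The vector $d_0X(\mathsf d(d_0),se_n'/d_0)$ is integral, and its $z$-component is primitive. So it lies in $X_0\mathrm{Sp}(V,\mathbb Z)$. It follows that $X$ is integral exactly when $\gamma=\gamma_1\mathsf d(d_0)$ with $\mathrm{den}(\gamma_1)\mid r$.

Unfold as in (4.1). The sum over $\gamma_1$ gives $\lambda_r$. The integral over $J(\mathbb Z)\backslash J(\mathbb R)$ is the one in Lemma 3.3, with $d_0$ in place of $d$. The remaining variables satisfy $\mathrm{ht}(g)\ll L^2$ and $|e_n'g_2|\ll LT/(rs)$. So each $d$ contributes
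$$\preccurlyeq d^{n+1/2}+\sum_{rd_0=d}\ \sum_{s\ge1}r^{n+1/2}d_0^{-n+1/2}\Big(\frac T{rs}\Big)^{2n}\preccurlyeq N^nd^{-n+1/2}.$$
Therefore
$$\Phi_0\preccurlyeq N^n(T\sqrt y)^{3/2-n}=T^{n+1}y^{-n/2}(Ty^{3/2})^{1/2}\le T^{n+1}y^{-n/2}.$$
This completes the proof. ∎

### 4.3. A covering argument

To a point $(h,\xi)\in\mathcal Z$ we attach the lattice
$$\mathcal M=\{(wh,\ T(w\xi-l)):w\in\mathbb Z^2,\ l\in\mathbb Z\}\subset\mathbb R^3,$$
which has covolume $T$. Let $\rho$ be the minimum of $\max(|wh|,T|w\xi-l|)$ over $(w,l)\ne0$. Minkowski's theorem gives $\rho\ll T^{1/3}$. Let $Y$ be the imaginary part of the representative of $h\cdot i$ in the standard fundamental domain.

**Proposition 4.3.** *For $L^{-4}\le r\ll T^{1/3}$,*
$$\int_{\rho\ge r,\ Y\le LT/r}|\Phi|^2\preccurlyeq N^{n+1}(T/r)^n .$$

*Proof.* Put $R=(T/r)^{1/2}$. Call $(w,l)$ *good* if $w$ is primitive and
$$\tfrac12L^7R\le|wh|\le2L^7R,\qquad T|w\xi-l|\le L^{-3}|wh| .$$
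We claim that every point in the domain of integration has $\gg R^3/(LT)$ good vectors. For $x\in\mathcal M$, write $w(x)$ for the corresponding $w$.

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\mathcal M$. Since $\lambda_1\ge r$, we have $\lambda_2\ll R$. Suppose that the first two minimal vectors have linearly dependent $w$. The lattice in their plane then has covolume at least $TY^{-1/2}$, so $\lambda_3\ll Y^{1/2}\le LR$. In either case there is a primitive rank two sublattice with a basis $x_1,x_2$ of length $O(LR)$ such that $w(x_1),w(x_2)$ are independent.

We use an elementary sieve bound. If $0<|D|\le N^{O(1)}$, then some integer $0\le a\le L$ avoids one prescribed residue class modulo each prime dividing $D$.

The vectors $x_1,x_2$ are independent modulo every prime, so $w(x_1)$ and $w(x_2)$ never both vanish modulo a prime. The sieve bound with $D=\det(w(x_1),w(x_2))$ gives a vector $x_3=x_1+ax_2$ with $w(x_3)$ primitive.

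The plane of $x_1,x_2$ contains a point of length $L^7R$ whose third coordinate is zero. Choose $x_4\in\mathcal M$ within distance $O(LR)$ of it.

There are $\gg R^3/T$ vectors $x\in\mathcal M$ with $|x|\le R$. For each of them, one of $x+x_4$ and $x+x_4+x_2$ has $w$ independent of $w(x_3)$. By the sieve bound, adding some $ax_3$ with $0\le a\le L$ makes $w$ primitive. The result lies within $O(L^3R)$ of $x_4$, so it is good. Each good vector arises $O(L)$ times, which proves the claim.

Now unfold the integral of $|\Phi|^2$ against the number of good vectors. The result is the integral of $|\Phi|^2$, with measure $d\xi\,dx\,dy/y^2$, over
$$y\asymp(L^7R)^{-2},\qquad|\xi_2|\le L^{-3}/(T\sqrt y),\qquad0\le x,\xi_1\le1 .$$
By Proposition 4.2 this is $\preccurlyeq(R^3/T)\,N^{n+1}R^{2n}$. Divide by the lower bound in the claim. ∎

### 4.4. The cuspidal region

In the standard fundamental domain, the condition $\rho\le L^{-4}$ means that there are integers $j\ge1$ and $a$ with
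$$j\le L^{-4}\sqrt y,\qquad\xi_2=a/j+\eta,\qquad|\eta|\le L^{-4}/(jT).\tag{4.4}$$
Note that this condition does not involve $\xi_1$.

**Lemma 4.4.** *If (4.4) holds, $y\le N^2$ and $t\ne0$, then $\Phi_t\preccurlyeq q^{1/2}(yq)^{n+1}$.*

*Proof.* Absorb $\eta$ into $\Omega$ by (4.3), and define $\mathsf k$ as in Proposition 4.2. For $\nu\in H(\mathbb R)$, put
$$\mathcal K(\nu)=\sum_{\delta\in\Delta_t}\mathrm e\big(a\,d(tX_0\delta)/j\big)\,\mathsf k(g_1^{-1}\delta\nu g_2).$$
Up to a phase, $\Phi_t$ is the integral of $\mathcal K(\mathsf n(x))\Psi(g_1)\overline{\Psi(g_2)}$. By the rapid decay of $\Psi$, we may assume that $\|g_2\|\le L$.

The function $\mathcal K$ is left invariant under $[j\Lambda,j^2\mathbb Z]$. After a dilation by $j$ it therefore lives on the fixed compact manifold $H(\mathbb Z)\backslash H(\mathbb R)$. It is bounded by $(N\|g_1\|)^{O(1)}$, and each $Z_w$-derivative multiplies this bound by
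$$O\big(j\|g_2\|\,y^{-1/2}L(L+|\eta|T\sqrt y)\big)=O(L^{-1}).$$
The oscillation of a function on this manifold is bounded by its $Z_w$-derivatives, and these have mean zero. By iteration, $\mathcal K$ differs from its mean by a negligible amount.

The mean is $\sum_{\gamma\in G(\mathbb Q)}c(\gamma)\,\mathsf k^H(g_1^{-1}\gamma g_2)$, where $\mathsf k^H(g)=\int_{H(\mathbb R)}\mathsf k(g\nu)\,d\nu$ and $c$ is bi-$\Gamma$-invariant. By Lemma 2.1, $c$ is supported on $\mathrm{den}(\gamma)=t/E$ with $E\mid t$, and there $|c(\gamma)|\le E^{n+1}\mathrm{den}(\gamma)$. By (b), (2.1) and (2.3), the eigenvalue of $c$ on $\Psi$ is $\preccurlyeq t^{n+3/2}$.

Since $\pi_\infty$ is tempered, the archimedean factor is $O(\int|\mathsf k^H|\,\Xi)$. By (2.4) and (2.1), this is $\preccurlyeq(yq/t)^{n+1}$. Finally $t\ll Lq$. ∎

### 4.5. The mass of the Poincaré series

Let $M\asymp N$, and write $P_M=\sum_t\mathrm e(t\xi_1)P_{M,t}$. For $t>0$, Poisson summation gives
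$$P_{M,t}=\sum_{\mu=m-t\xi_2>0}S(m,M;t)\,I_t(\mu)\,\mathrm e(\mu x),$$
where $S$ is the Kloosterman sum and
$$|I_t(\mu)|=\frac{2\pi\sqrt{My}}t(\mu y)^{\frac{\kappa-1}2}e^{-2\pi\mu y}\Big|J_{\kappa-1}\Big(\frac{4\pi\sqrt{\mu M}}t\Big)\Big|\ll y\Big(\frac qt\Big)^{1/2}e^{-\mu y}\min\Big(1,\frac qt\Big)^{\kappa-1}.$$
The region $y>N^2$ is negligible in all our integrals. For $N^{-1/2}\le y\le N^2$, we may keep only the terms with
$$1\le|t|\le Lq,\qquad|m-t\xi_2|\le L/y.\tag{4.5}$$
Such a term gives a vector $(w,l)=((0,t),m)$, which shows that $\rho\le LT/y$. Therefore
$$P_M\text{ is negligible unless }Y\le LT/\rho.\tag{4.6}$$

**Lemma 4.5.** *For $L^{-4}\le r\ll T^{1/3}$, we have $\int_{\rho\le r}|P_N|^2\preccurlyeq Tr^3$.*

*Proof.* Put $\sigma=r/T$, and let $\|\cdot\|$ denote the distance to $\mathbb Z$. A vector realizing $\rho\le r$ has $w\neq0$, so $w=jw_0$ with $j\geq1$ and $w_0$ primitive. Unfold the sum over $w_0$, and apply Parseval's identity and Weil's bound. This gives
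$$\int_{\rho\le r}|P_N|^2\preccurlyeq1+\sum_{j\geq1}\int_{j^2/r^2\le y\le L^2N}q\sum_{t\le Lq}\ \sum_{d\mid(t,N)}d\cdot\mathrm{vol}_{j,t,d}\ dy .$$
Here $\mathrm{vol}_{j,t,d}$ is the sum over $m\in d\mathbb Z$ of the measure of
$$\{\xi_2\in[0,1]:\ |m-t\xi_2|\le L/y,\ \|j\xi_2\|\le\sigma\}.$$

Put $c=(jd,t)$. As $m$ runs over the multiples of $d$ modulo $t$, the number $jm/t$ runs $c/d$ times over $(c/t)\mathbb Z/\mathbb Z$. Writing $\xi_2=m/t+\eta$, we find
$$d\cdot\mathrm{vol}_{j,t,d}\le c\int_{|\eta|\le L/(ty)}\#\{a\in\mathbb Z:|ac/t+j\eta|\le\sigma\}\,d\eta\ll\frac{L\sigma}y+\frac{c\sigma}j .$$
Indeed, the integrand has period $c/(jt)$, and its integral over a period is $2\sigma/j$.

The sum of $(jd,t)$ over the multiples $t\le Lq$ of $d$ is $\preccurlyeq q$. Since $q^2=N/y$, the total is
$$\preccurlyeq N\sigma\sum_j\int_{j^2/r^2\le y\le L^2N}\Big(\frac1{y^2}+\frac1{jy}\Big)dy\preccurlyeq N\sigma(r^2+1)\preccurlyeq Tr^3 .$$
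This proves the lemma. ∎

### 4.6. Proof of the main results

Let $P$ be a linear combination of the $P_M$ with $N\le M\le(1+c_0)N$, whose coefficient vector has $\ell^2$-norm 1. We first estimate the part of $\langle\Phi,P\rangle$ where $\rho\le L^{-4}$.

Split this region into dyadic ranges of $y$, and apply Parseval's identity in $\xi_1$. By (4.5), we need only consider $1\le|t|\le Lq$. For each such $t$, we need only consider a set of $\xi_2$ of measure $O(L/y)$. By Lemma 4.4, the integral of $\sum_t|\Phi_t|^2$ over these sets is
$$\preccurlyeq q\cdot q(yq)^{2n+2}\cdot y^{-2}=N^{2n}q^{4-2n}.$$
By the Cauchy–Schwarz inequality, each dyadic range contributes
$$\preccurlyeq N^nq^{2-n}\Big(\int_{Y\asymp y}|P|^2\Big)^{1/2}.\tag{4.7}$$

*Proof of Theorem 1.1.* Take $n=3$ and $P=P_N$. Then $\int_{Y\asymp y}|P|^2\ll N/y=q^2$, so (4.7) is $\preccurlyeq N^3$.

Split the rest of $\mathcal Z$ into $O(\log N)$ regions $r\le\rho\le2r$, with $L^{-4}\le r\ll T^{1/3}$. By (4.6), we may assume that $Y\le LT/r$ there. By Proposition 4.3 and Lemma 4.5, each region contributes
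$$\preccurlyeq\big(N^4(T/r)^3\big)^{1/2}\big(Tr^3\big)^{1/2}=N^3 .$$
Thus $\langle\Phi,P_N\rangle\preccurlyeq N^3$, and (4.2) gives $b(N)\preccurlyeq1$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

*Proof of Theorem 1.2.* Take $n=2$. Then (4.7) is $\preccurlyeq N^2\|P\|$. By (4.6) and Proposition 4.3 with $r=L^{-4}$, the rest of $\mathcal Z$ also contributes $\preccurlyeq(N^3T^2)^{1/2}\|P\|=N^2\|P\|$. We have $\|P\|\asymp N^{1/2}$. By duality and (4.2),
$$\sum_{N\le M\le(1+c_0)N}b(M)^2\preccurlyeq N .$$
Summing over a geometric progression of values of $N$ proves the theorem. ∎
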